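# Faster High-Accuracy Multicommodity Flow Using Relative Leverage Scores

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multicommodity flow is well understood when the running time may depend polynomially on $1/\epsilon$. When only a polylogarithmic dependence is allowed and there are many commodities, the best known algorithms take cubic time even on sparse graphs. We give an algorithm for minimum cost $k$-commodity flow on a directed graph with $m$ edges that runs in time $\tilde O(m^{1.55}(m+k))$, where $\tilde O$ hides factors polylogarithmic in $1/\epsilon$ and in the size and magnitude of the input. Maximum concurrent flow and maximum weighted multicommodity flow therefore take time $\tilde O(m^{2.55})$ for any number of source-sink pairs. The algorithm is an interior point method for block-angular linear programs. With $m$ linking constraints it coordinates the blocks only $\tilde O(\sqrt m)$ times, regardless of their number and size.

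## 1 Introduction

In a multicommodity flow problem, $k$ commodities share a directed graph with $n$ vertices, $m$ edges and capacities $u$. Commodity $i$ has a demand vector $d_i$ and a cost vector $c_i$. The task is to find nonnegative flows $f_1,\dots,f_k$, with $f_i$ having excess $d_i$, that minimize $\sum_i c_i^Tf_i$ subject to

$$\sum_i f_i(e)\le u(e)\qquad\text{for every edge } e .$$

Maximum concurrent flow and maximum weighted multicommodity flow reduce to this problem, in both directed and undirected graphs. For these two, pairs with a common source can be merged, so $k\le n$. We call an algorithm *high-accuracy* if its running time is polylogarithmic in the inverse of the error $\epsilon$.

### 1.1 Related Work

Kelner, Miller and Peng [KMP12] brought electrical flows to this problem and obtained time $\tilde O(m^{4/3}\mathrm{poly}(k,\epsilon^{-1}))$ on undirected graphs. This was improved in [KLOS14], and then to $\tilde O(mk/\epsilon)$ by Sherman [She17]. Chen, Graur and Sidford [CGS25] reached $m^{1+o(1)}k/\epsilon$ on directed graphs. See [Kol26] for a recent account of this line of work.

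High accuracy has proved harder. Already two commodities can encode a general sparse linear program [DKZ22]. The known bounds are as follows, where $\omega\ge2$ is the matrix multiplication exponent and subpolynomial factors are omitted.

| Method | Time | $m=O(n)$, $k=n$ |
|---|---|---|
| Vaidya [Vai89] | $k^{2.5}m^{1.5}n$ | $n^5$ |
| Lee and Sidford [LS15] | $(m+nk)^{2.5}$ | $n^5$ |
| Cohen, Lee and Song [CLS19] | $(mk)^{\max(\omega,\,13/6)}$ | $\ge n^{4}$ |
| van den Brand and Zhang [BZ23] | $k^{2.5}m^{0.5}n^{\omega-0.5}$ | $\ge n^{4.5}$ |
| Cutting planes on the edge prices [LSW15, JLSW20] | $m^2(m+k)$ | $n^3$ |
| **This paper** | $m^{1.55}(m+k)$ | $n^{2.55}$ |

The interior point methods in this table take at least $\sqrt{nk}$ iterations, because they pay for every flow conservation constraint. Barrier versions of Dantzig–Wolfe and Benders decomposition, such as [Zha01], likewise pay for the total size of the blocks. Cutting planes avoid this cost but need $\tilde O(m)$ iterations. In [KMP12], $k^{1/2}m^{1/2}n^2$ is identified as a natural limit for interior point methods that apply a dense inverse in every iteration. In the last column this is again $n^3$.

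### 1.2 Our Work

Consider a commodity that has just two disjoint routes, each very long. It contributes many variables to the linear program. Yet it can affect the other commodities in only one way, by shifting flow from one route to the other. More generally, the commodities interact only through the $m$ edge loads, so one may hope that $\sqrt m$ rounds of coordination suffice.

We measure the influence of a variable on the edge loads by its **relative leverage score**. These scores sum to $m$, whatever $k$ is. We follow a central path on which every variable has weight one plus a large multiple of its score.

Weighting by ordinary leverage scores goes back to Vaidya and Atkinson [VA93] and to Lee and Sidford [LS14]. Their analyses use the fact that these scores are multiplicatively stable, and relative scores are not. The middle edge of a balanced Wheatstone bridge carries no current, but an arbitrarily small change elsewhere gives it some. What remains true is that the square roots of the relative scores are stable in $\ell_2$.

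This leads to an algorithm that runs at two speeds. A single commodity may need many small steps, but each of them costs only a few Laplacian solves. The dense $m\times m$ matrix that couples the commodities changes much more slowly, so during a round each commodity can move without hearing from the others. The danger is that their uncoordinated corrections amplify one another. We rule this out by an energy inequality that every commodity satisfies separately.

We borrow several tools. Tracking noisy weights with an exponential potential is from [LS14, CLS19]. A primal-dual centrality condition with slightly perturbed exponents appears in [BLSS20]. Relative scores are the variance function of $D_s$-optimal design [Kie61]. Our row sampling follows [SS11].

**Theorem 1.1.** *Let the capacities, demands and costs be integers of magnitude at most $\mathsf U$, and let $0<\epsilon<1$. There is a randomized algorithm that runs in time*

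$$m^{1.55}(m+k)\cdot\mathrm{polylog}(mk\mathsf U/\epsilon)$$

*and, with high probability, does one of the following. It correctly reports that the instance is infeasible, or it returns nonnegative flows that obey the capacities, miss the demands by at most $\epsilon$ in total, and cost at most $\mathrm{OPT}+\epsilon$.*

**Corollary 1.2.** *In a directed or undirected graph with any number of source-sink pairs, a $1-\epsilon$ approximate maximum concurrent flow or maximum weighted multicommodity flow can be computed in time $m^{2.55}\,\mathrm{polylog}(m\mathsf U/\epsilon)$. The output is one flow per source.*

Whatever the value of $\omega$, this improves on every earlier row of the table for sparse graphs with $k\ge n^{0.28}$, and for $k=n$ whenever $m\le n^{1.9}$. Section 3 outlines the algorithm. The result for general block-angular programs is Theorem 6.2.

## 2 Preliminaries

Operations on vectors are entrywise, and a vector written in front of a matrix acts as a diagonal matrix. The Euclidean and spectral norms are written $\|\cdot\|$, and $V_j$ is row $j$ of $V$. The index $i$ is reserved for blocks. Time means the number of operations on real numbers, including elementary functions and Gaussian samples.

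### 2.1 Block-Angular Programs

We consider the program

$$\min\ c^Tx\quad\text{subject to}\quad Ax=b,\quad x\in X=\{x\in\mathbb R^N_{\ge0}: Bx=d\}. \tag{1}$$

Here $A=[A_1\cdots A_k]$ has $m$ rows, and $B$ is block diagonal with blocks $B_1,\dots,B_k$. Block $i$ has $N_i$ variables. Let $D\ge N$ be larger than a suitable absolute constant, and assume the following.

- **(A1)** The entries of $A$, of $c$ and of every $x\in X$ have magnitude at most $D$.
- **(A2)** We are given a feasible $x^0\ge 1/D$ with $1/x^0\in\mathrm{range}(B^T)$.
- **(A3)** Whenever $\|b'-b\|\le1/D$, some $x\in X$ has $Ax=b'$.

Section 8 puts flows in this form. From now on $\tilde O$ hides powers of $\log D$, and events of high probability fail with probability $D^{-c}$ for any desired constant $c$. We call $s$ a *slack vector* for the prices $y\in\mathbb R^m$ if $s-c-A^Ty\in\mathrm{range}(B^T)$. In that case

$$s^T(x'-x)=(c+A^Ty)^T(x'-x)\qquad\text{for all } x,x'\in X, \tag{2}$$

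and the same identity holds within each block.

We use three standard concentration bounds.

**Fact 2.1.** *Each of the following holds with high probability.*

1. *For a fixed matrix $F$, the average of $\|F\xi\|^2$ over $\Theta(\gamma^{-2}\log D)$ independent copies of a centered Gaussian vector $\xi$ is $(1\pm\gamma)\,\mathbb E\|F\xi\|^2$.*
2. *[KL17] If $0\preceq\Sigma\preceq I$, the empirical covariance of $\Theta(\gamma^{-2}(\mathrm{tr}\,\Sigma+\log D))$ samples of $N(0,\Sigma)$ is within $\gamma$ of $\Sigma$ in spectral norm.*
3. *[Tro12] Let $F_j$ be independent mean-zero matrices with dimensions at most $D^2$. If each $\|F_j\|$, as well as $\|\sum\mathbb EF_jF_j^T\|$ and $\|\sum\mathbb EF_j^TF_j\|$, is $O(\gamma)$ with $\gamma\le1/\log D$, then $\|\sum F_j\|=O(\sqrt{\gamma\log D})$.*

### 2.2 Relative Leverage Scores

Let $g\in\mathbb R^N_{>0}$ be conductances and $G=\mathrm{diag}(g)$. Let $Q(g)$ be the orthogonal projection onto $\ker(BG^{1/2})$, which is block diagonal. A **block operation** is the multiplication of a vector by $Q_i(g)$, $A_i$ or $A_i^T$, and we let it include $O(m+N_i)$ further arithmetic. Define

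$$W(g)=Q(g)G^{1/2}A^T,\qquad H(g)=W^TW=\sum_iH_i,\qquad H_i=W_i^TW_i .$$

Two identities follow directly:

$$\|W_i(g)y\|^2=\min_\phi\sum_j g_j(A_i^Ty-B_i^T\phi)_j^2,\qquad A\Delta=W^TG^{-1/2}\Delta\ \text{ if } B\Delta=0. \tag{3}$$

For flows, the first expression is the energy of an electrical problem in which $y$ places a battery on each edge.

By (A3), for each unit vector $y$ there is an $x\in X$ with $1/D=y^TA(x-x^0)\le\|Wy\|\,\|G^{-1/2}(x-x^0)\|$. So $H$ is positive definite, and its eigenvalues lie in $D^{\pm O(1)}$ when the conductances do. The **relative leverage score** of variable $j$ is $W_jH^{-1}W_j^T$. These scores sum to $m$.

### 2.3 Centered States

Fix the parameters

$$\theta=\frac1{300\ln D},\qquad \eta=\theta^9,\qquad \delta=\frac{\theta^{12}}{\sqrt m},\qquad \ell=\lceil\theta^{-5}\rceil .$$

All constants in $O(\cdot)$ are absolute, so $\theta$ is small compared with each of them.

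A *state* consists of a positive $x\in X$, prices $y$ with a positive slack vector $s$, numbers $\mu\in[D^{-3},D^3]$ and $\Lambda\in[1/D,N/m]$, and a positive definite $m\times m$ matrix $K$. It need not satisfy $Ax=b$. The matrix $K$ is a slowly moving substitute for $H$. Unless another argument is shown, $Q$, $W$ and $H$ are evaluated at

$$g=(x/s)^{1-\theta}.$$

Put $U=K^{-1/2}$ and $V=\sqrt\Lambda\,WU$. The target weights and the errors in meeting them are

$$w_j=1+\|V_j\|^2,\qquad v_j=\ln\frac{x_js_j}{\mu w_j}.$$

The two residuals are

$$\rho=\frac{U(Ax-b)}{\sqrt{\mu\Lambda}},\qquad M=UHU-I,\qquad\text{so that}\quad V^TV=\Lambda(I+M).$$

A state is **centered** if it satisfies three conditions.

- **(C1)** $\Psi_i:=\sum_{j\in\text{block } i}\cosh(v_j/\theta^5)\le D^4$ for all $i$. This implies $|v_j|\le\theta^4$.
- **(C2)** $\mathcal R^2:=2(1-\theta)\|\rho\|^2+\|M\|_F^2\le\theta^{10}$.
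- **(C3)** $D^{-30}\le x_j/s_j\le D^{30}$ for all $j$. This implies $g_j=e^{\pm1/10}\,x_j/s_j$.

## 3 Overview of Our Approach

The algorithm has three layers.

**The outer layer** (Section 6) runs $\tilde O(\sqrt m)$ rounds. Let $H^{(\nu)}$ be the value of $H$ at the start of round $\nu$, with $H^{(\nu)}=H^{(0)}$ for $\nu<0$. The matrix $K$ of that round is the moving average

$$K^{(\nu)}=\sum_{l=1}^{\ell}\theta^4(1-\theta^4)^{l-1}H^{(\nu-l)}. \tag{4}$$

A superscript $+$ denotes the value in the next round. Note that $K^+$ is already determined when the current round begins. The round sets

$$y^+=y+\Delta y,\quad \Delta y=\theta^4K^{-1}(Ax-b),\qquad \mu^+=\mu e^{\delta_\mu},\qquad\Lambda^+=\Lambda e^{\delta_\Lambda}.$$

Here $|\delta_\mu|,|\delta_\Lambda|\le\delta$, and $\delta_\mu=0$ unless $\Lambda=N/m$. In normalized form, the changes in $y$ and $K$ are

$$z=\frac{U^{-1}\Delta y}{\sqrt{\mu\Lambda}}=\theta^4\rho,\qquad E=I-UK^+U .$$

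**The sampling layer** (Section 7) lets the blocks work with $K$ and $E$ without these matrices being formed. It implicitly defines a matrix $\hat E$ with $\|\hat E-E\|_F=O(\eta^2)$, and supplies independent *batches*. A batch consists of $\tilde O(1)$ pairs $(U\xi,U\hat E\xi)$, where $\xi$ is a centered Gaussian whose covariance is within $\eta$ of $I$. By Fact 2.1(1), one batch and $\tilde O(1)$ block operations suffice to estimate, within a factor $1\pm O(\eta)$, the row norms of $V_i$ and any norm $\|hV_i+V_i\hat E\|_F$.

This layer also gives block $i$ a *budget* $R_i$. It is at least, and within a constant factor of,

$$\|V_iz\|+\|V_iE\|_F+\eta\sqrt{\Lambda/k}+\theta^{-3}\Big(\|V_i(\hat E-E)\|_F+\delta\|V_i\|_F+|\delta_\mu|\sqrt{N_i}\Big). \tag{5}$$

**The inner layer** (Section 5) moves block $i$ to the new prices in $\tilde O(1+R_i)$ steps, independently of the other blocks.

## 4 Properties of Centered States

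We begin with the identity that replaces multiplicative stability. Dots denote derivatives in time.

**Lemma 4.1.** *If $g$ varies differentiably and $h=\dot g/g$, then*

$$\dot W=\tfrac12(2Q-I)\,hW,\qquad \dot H_i=W_i^T\,h\,W_i .$$

*The matrix $2Q-I$ is orthogonal, and $(2Q-I)W=W$.*

**Proof.** We have $W=G^{1/2}(A^T-B^T\Phi)$ for a differentiable matrix $\Phi$. Differentiating and applying $Q$ gives $Q\dot W=\frac12QhW$. Differentiating $BG^{1/2}W=0$ gives $(I-Q)\dot W=-\frac12(I-Q)hW$. Adding these proves the first formula. The remaining claims follow because $Q$ is an orthogonal projection with $QW=W$. ∎

**Lemma 4.2.** *Suppose the current state and all earlier ones are centered. Then:*

1. *$\|z\|\le\eta$, $\ \|E+\theta^4M\|_F\le\eta^2$ and $\|E\|_F\le2\eta$. The matrices $K$ and $H$ of the last $\ell$ rounds are within a factor $2$ of the current $K$.*
2. *$\sum_iR_i^2=O(\eta^2\Lambda)$.*
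3. *The point $\bar x=x-G^{1/2}WH^{-1}(Ax-b)$ is feasible for (1), satisfies $|\bar x-x|\le x/2$, and costs at most $\mathrm{OPT}+9\mu N$.*
4. *$\|y\|,\|y^+\|\le D^6$.*

**Proof.** *Part 1.* The bound on $z$ follows from (C2). By induction, $K$ changed by a factor $1\pm2\eta$ in each earlier round. Since $\ell\eta=O(\theta^4)$, this and (C2) give the last claim. By (4),

$$E=-\theta^4M+\theta^4(1-\theta^4)^\ell\,UH^{(\nu-\ell)}U,$$

and $(1-\theta^4)^\ell\le D^{-300}$.

*Part 2.* Square (5) and sum over $i$. Use $V^TV\preceq2\Lambda I$, the identity $\theta^{-6}\delta^2m=\eta^2$, and $\delta_\mu^2N\le\delta^2m\Lambda$.

*Parts 3 and 4.* We have $B\bar x=d$, and $A\bar x=b$ by (3). Also

$$x-\bar x=\sqrt{\mu g}\;V(I+M)^{-1}\rho .$$

Similarly, $s'=s+G^{-1/2}W\Delta y=s+\sqrt{\mu/g}\;Vz$ is a slack vector for $y^+$. By (C1) and (C3), $\sqrt{\mu g_j}\,\|V_j\|\le2x_j$ and $\sqrt{\mu/g_j}\,\|V_j\|\le2s_j$. Hence $|\bar x-x|\le x/2$ and $|s'-s|\le s/2$.

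Since $\sum_jw_j\le3N$, both $\bar x^Ts$ and $\bar x^Ts'$ are at most $9\mu N$. For $y'\in\{y,y^+\}$ and any $x'\in X$, identity (2) then gives

$$0\le9\mu N+c^T(x'-\bar x)+y'^T(Ax'-b).$$

Taking $x'$ optimal proves Part 3. Taking $Ax'-b=-y'/(D\|y'\|)$, which (A3) permits, gives $\|y'\|\le10D^5$. ∎

The next lemma lets each block maintain (C3) on its own.

**Lemma 4.3.** *Let $x_i>0$ satisfy $B_ix_i=d_i$, and let $s_i$ be its slack vector for prices $y'$ with $\|y'\|\le D^6$. If $D^{-4}\le x_js_j\le D^5$ throughout the block, then (C3) holds in the block.*

**Proof.** By (2) and (A1), $s_i^Tx_i^0=s_i^Tx_i+(c_i+A_i^Ty')^T(x_i^0-x_i)\le D^{11}$. So $s_j\le D^{12}$. Therefore $x_j/s_j=x_js_j/s_j^2\ge D^{-28}$ and $x_j/s_j=x_j^2/(x_js_j)\le D^6$. ∎

## 5 Rerouting a Single Commodity

We view a round as the time interval $[0,1]$. At time $t$ the four shared parameters are

$$y+t\Delta y,\qquad \mu e^{t\delta_\mu},\qquad \Lambda e^{t\delta_\Lambda},\qquad (1-t)K+tK^+ .$$

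The symbols $\mu$, $\Lambda$ and $U$ keep their values from the start of the round, and $V(t)=\sqrt\Lambda\,W(g(t))U$. The target weights at time $t$ are then

$$w_j(t)=1+\|Y_j(t)\|^2,\qquad Y(t)=e^{t\delta_\Lambda/2}\,V(t)(I-tE)^{-1/2}. \tag{6}$$

The errors $v(t)$ and the potential $\Psi_i(t)$ are defined from the parameters at time $t$. In the algorithm and in the proof below, all vectors are restricted to block $i$ and we drop the index.

> **Algorithm 1: Reroute**
>
> Divide $[0,1]$ into $\lceil R\,\theta^{-10}\rceil$ equal steps. At the start of each step, take a fresh batch and do the following.
>
> 1. Let $q=\sqrt{xs/\mu}$. Estimate the row norms of $V$ to obtain $\hat v$ with $\|\hat v-v\|_\infty=O(\eta)$. Let $\hat e$ be the unit vector in the direction $-\sinh(\hat v/\theta^5)/q$, or any unit vector if this is zero.
> 2. Let $\bar Q=Q(x/s)$, $\ \chi=W(x/s)\Delta y/\sqrt\mu$ and $r(\beta)=\beta(2\bar Q-I)\hat e-2\chi$.
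> 3. Let $\hat T(\beta)$ be the batch estimate of $\big\|(1-\theta)\frac{r(\beta)}qV+V\hat E\big\|_F$. By solving a quadratic, find $\beta\ge0$ with $\beta=\hat T(\beta)+\theta^2R$.
> 4. Let $a=\beta\hat e$ and $r=r(\beta)$. For the duration of the step, move with the constant velocities
> $$\dot x=\frac{x(a+r)}{2q},\qquad \dot s=\frac{s(a-r)}{2q}.$$

Line 3 makes the block pursue its target weights just slightly faster than they move. A lower speed could lose the targets. A much higher speed could disturb the other blocks.

**Theorem 5.1.** *Suppose the current state and all earlier ones are centered. With high probability, Reroute ends with a positive $x_i^+$ satisfying $B_ix_i^+=d_i$ and a positive slack vector $s_i^+$ for $y^+$, and (C1) and (C3) hold in block $i$. Moreover:*

1. *At all times, $\|\dot V_i\|_F=O(R_i/\theta)$ and $\|g^{-1/2}\dot x_i\|=O(\sqrt\mu R_i/\theta)$.*
2. *With $V_i=V_i(0)$,*

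$$\frac{4(1-\theta)}\mu\big\langle A_i(x_i^+-x_i),\Delta y\big\rangle-2\Lambda\big\langle U(H_i^+-H_i)U,E\big\rangle\le\|V_iE\|_F^2-\frac\theta2\|V_iz\|^2+O(\theta^3R_i^2).$$

**Proof.** We have $(a+r)/2=\bar Qa-\chi$ and $(a-r)/2=(I-\bar Q)a+\chi$. Also $x/q=\sqrt{\mu x/s}$ and $s/q=\sqrt{\mu s/x}$. Hence $B\dot x=0$ and $\dot s-A^T\Delta y\in\mathrm{range}(B^T)$, so the linear conditions are preserved. It also follows that

$$\beta^2-\|r\|^2=\frac4\mu\langle\dot x,\dot s\rangle=\frac4\mu\langle A\dot x,\Delta y\rangle. \tag{7}$$

We prove by induction that at the start $t_0$ of each step

$$\Psi(t_0)\le D^4,\qquad\text{(C3) holds},\qquad\|V(t_0)-V(0)\|_F\le R/\theta^2. \tag{8}$$

Assume (8). By Lemma 4.2, $\|Vz\|$ and $\|VE\|_F$ have changed by $O(\theta^7R)$ since time $0$, and $\|V\|_F\le3\sqrt N$. By (5),

$$\|Vz\|+\|VE\|_F=O(R),\qquad \|V(\hat E-E)\|_F+\delta\|V\|_F+|\delta_\mu|\,\|q\|=O(\theta^3R). \tag{9}$$

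The bound on $\Psi$ gives $q_j^2=(1\pm O(\theta^4))\,w_j$. In particular,

$$\tfrac12\le q_j\le D,\qquad \|V_j\|\le(1+O(\theta^4))\,q_j. \tag{10}$$

Finally, (3) and (C3) give $\|\chi\|^2=e^{\pm1/10}\|Vz\|^2$.

*The speed is bounded.* As $\beta$ varies, the matrices in line 3 stay in a two-dimensional space that does not depend on the current batch except through $\hat e$. We use separate halves of the batch for lines 1 and 3, so this space is fixed when line 3 is reached. Apply Fact 2.1(1) to an orthonormal basis of the space and to the sum and difference of its two elements. This shows that $\hat T(\beta)$ has relative error $O(\eta)$ for all $\beta$ at once.

Since $\|r(\beta)\|\le\beta+2\|\chi\|$, bounds (9) and (10) give $\hat T(\beta)\le(1-\theta/2)\beta+O(R)$. So the equation in line 3 has a solution, and every solution satisfies

$$\beta,\ \|r\|=O(R/\theta).$$

*Little changes within a step.* A step lasts at most $\theta^{10}/R$. By (10), each $x_j$ and $s_j$ changes by a factor $1\pm O(\eta)$, and so stays positive. Keep $q$ at its value at $t_0$, and let $h=\dot g/g$. Throughout the step,

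$$\Big\|q\,\tfrac{d}{dt}\ln(xs)-a\Big\|=O(\theta^8R),\qquad\|qh-(1-\theta)r\|=O(\theta^8R). \tag{11}$$

Lemma 4.1 and (10) give

$$\|\dot V\|_F=\tfrac12\|hV(t)\|_F\le O(R/\theta)\,\big(1+\|V(t)-V(t_0)\|_F\big).$$

It follows that $\|V(t)-V(t_0)\|_F=O(\eta)$ and $\|\dot V\|_F=O(R/\theta)$. This proves the last condition of (8) for the next step. Together with line 4 and (C3), it also proves Part 1. Furthermore, (9) holds throughout the step, each $w_j$ changes by a factor $1\pm O(\eta)$, and $\|v(t)-\hat v\|_\infty=O(\eta)$.

Define $T(t)=\|hV(t)+V(t)E\|_F$. The estimates just obtained show that $T(t)=\hat T(\beta)\pm O(\theta^3R)$. Hence, throughout the step,

$$\beta=T(t)+\theta^2R\pm O(\theta^3R). \tag{12}$$

*The block keeps up with its targets.* Differentiating (6) with Lemma 4.1 gives

$$2\dot Y=e^{t\delta_\Lambda/2}(2Q-I)\big[hV+VE(I-tE)^{-1}+\delta_\Lambda V\big](I-tE)^{-1/2}.$$

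So $2\|\dot Y\|_F\le T(t)+O(\theta^3R)$. Since $|\dot w_j|\le2\sqrt{w_j}\,\|\dot Y_j\|$, we obtain $\|q\,\dot w/w\|\le T(t)+O(\theta^3R)$. Combining this with (9), (11) and (12) yields

$$\|q\dot v-\beta\hat e\|\le\beta-\tfrac12\theta^2R .$$

Let $p=\sinh(v(t)/\theta^5)/q$ and $\hat p=\sinh(\hat v/\theta^5)/q$. Because $\cosh\le|\sinh|+1$, we have $\|p-\hat p\|\le O(\theta^4)(\|p\|+\sqrt N)$.

Suppose $\Psi(t)\ge D^4$. Then one of its terms is at least $D^3$, so $\|p\|\ge\sqrt N$ by (10). Thus $\langle p,\hat e\rangle\le-(1-O(\theta^4))\|p\|$, and

$$\theta^5\dot\Psi=\langle p,q\dot v\rangle\le\|p\|\big(O(\theta^4)\beta-\tfrac12\theta^2R\big)<0 .$$

Therefore $\Psi$ never exceeds $D^4$. It follows that $D^{-4}\le x_js_j\le D^5$, and Lemmas 4.2(4) and 4.3 give (C3). This completes the induction.

*Part 2.* We bound $T(t)^2$ from both sides. By (12),

$$T(t)^2\ge\beta^2-4\theta^2R\beta\ge(1-\theta/2)\beta^2-8\theta^3R^2 .$$

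By (10) and (11), $\|hV\|_F^2\le(1-3\theta/2)\|r\|^2+O(\theta^7R^2)$. This gain is the purpose of the exponent $1-\theta$ in $g$. Lemma 4.1 gives $V^ThV=\Lambda U\dot HU$, so

$$T(t)^2\le(1-3\theta/2)\|r\|^2+2\Lambda\langle U\dot HU,E\rangle+\|V(0)E\|_F^2+O(\theta^7R^2).$$

Comparing the two bounds,

$$(1-\theta)(\beta^2-\|r\|^2)+\frac\theta2(\beta^2+\|r\|^2)\le2\Lambda\langle U\dot HU,E\rangle+\|V(0)E\|_F^2+O(\theta^3R^2).$$

Since $2\|\chi\|\le\beta+\|r\|$, we have $\beta^2+\|r\|^2\ge2\|\chi\|^2\ge\|V(0)z\|^2-O(\theta^7R^2)$. Substitute this and (7), and integrate over $[0,1]$. ∎

## 6 Algorithm for Block-Angular Programs

> **Algorithm 2: BlockAngular**
>
> 1. Set $x=x^0$, $\ y=0$, $\ \mu=D^3$, $\ \Lambda=1/D$ and $s=c+\mu/x^0$.
> 2. Raise $\Lambda$ to $N/m$, and then lower $\mu$ to $D^{-3}$, by a factor of at most $e^\delta$ per round. In each round, compute $\Delta y$, the budgets and the batches, and run Reroute on every block.
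> 3. Return the point $\bar x$ of Lemma 4.2.

Theorem 5.1 handles (C1) and (C3). For (C2), we add up the energy inequalities of the blocks.

**Lemma 6.1.** *With high probability, the state is centered after every round.*

**Proof.** Initially $s$ is a slack vector by (A2). We have $xs/\mu=1\pm1/D$, $\ 1\le w_j\le1+2/D$, $\ \rho=0$ and $\|M\|_F\le D^{-1}$. So the initial state is centered.

Now consider one round, and define

$$\Delta\rho=\frac{UA(x^+-x)}{\sqrt{\mu\Lambda}},\qquad \Delta M=U(H^+-H)U+E .$$

Then $M+\Delta M=U(H^+-K^+)U$.

Theorem 5.1(1) and Lemma 4.2(2) show that the full matrix $V$ satisfies

$$\|V(t)-V(0)\|_F=O(\theta^8\sqrt\Lambda). \tag{13}$$

Hence $\|V(t)\|\le2\sqrt\Lambda$ and $\|\Delta M\|_F=O(\theta^8)$. By (3), $UA\dot x=V(t)^Tg^{-1/2}\dot x/\sqrt\Lambda$, so the same two results give $\|\Delta\rho\|=O(\theta^8)$.

Sum Theorem 5.1(2) over the blocks, divide by $\Lambda$, and subtract $2\|E\|_F^2$ from both sides. Since $V^TV=\Lambda(I+M)$, we get

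$$4(1-\theta)\langle\Delta\rho,z\rangle-2\langle\Delta M,E\rangle\le-(1-\theta^5)\Big(\|E\|_F^2+\frac\theta2\|z\|^2\Big)+O(\theta^{21}).$$

Substitute $z=\theta^4\rho$, replace $E$ by $-\theta^4M$ using Lemma 4.2(1), and divide by $\theta^4$:

$$4(1-\theta)\langle\Delta\rho,\rho\rangle+2\langle\Delta M,M\rangle\le-\frac{\theta^5}5\mathcal R^2+O(\theta^{17}).$$

Consequently,

$$2(1-\theta)\|\rho+\Delta\rho\|^2+\|M+\Delta M\|_F^2\le\Big(1-\frac{\theta^5}5\Big)\theta^{10}+O(\theta^{16}).$$

The new value of $\mathcal R^2$ is normalized by $K^+,\mu^+,\Lambda^+$ in place of $K,\mu,\Lambda$. This changes the left side by a factor $1\pm O(\eta)$. The result is at most $\theta^{10}-\theta^{15}/5+O(\theta^{16})\le\theta^{10}$. ∎

**Theorem 6.2.** *Assume (A1)–(A3). With high probability, BlockAngular finds $x\in X$ with $\|Ax-b\|\le1/D$ and $c^Tx\le\mathrm{OPT}+1/D$. It uses $\tilde O(\sqrt m)$ rounds, a total of*

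$$\tilde O\big(\sqrt m\,(k+m)+\sqrt{kN}\big)$$

*block operations, and $\tilde O\big((1+\sqrt N/m)\,m^{2.547}\big)$ additional time.*

**Proof.** Correctness follows from Lemmas 6.1 and 4.2(3). The small error in $Ax=b$ comes from applying $H^{-1}$ iteratively in the last line. The number of rounds is $O(\delta^{-1}\log D)=\tilde O(\sqrt m)$.

By Lemma 4.2(2) and the Cauchy–Schwarz inequality, the blocks together take $\tilde O(k+\sqrt{k\Lambda})$ steps in a round, and $\Lambda\le N/m$.

All blocks use the same sequence of batches. This is valid because the state of a block at the start of a step depends only on earlier batches. So a round needs $\tilde O(1+\max_iR_i)=\tilde O(\sqrt{N/m})$ batches. Lemmas 7.1 and 7.2 bound the remaining work. ∎

## 7 Efficient Estimation of the Coupling Matrix

Writing down $H$ would take $mk$ block operations. We avoid this by sampling rows of $W$ and maintaining an explicit preconditioner $Z\in\mathbb R^{m\times m}$ with

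$$\|Z^TKZ-I\|\le\tfrac12-\eta. \tag{14}$$

Richardson iteration preconditioned by $ZZ^T$ then solves a system in $K$, or in any close approximation of $K$, in $O(\log D)$ iterations.

We also use Le Gall's bound [LG12]: an $m\times m$ matrix can be multiplied by an $m\times\sqrt m$ matrix in time $O(m^{2.047})$. The same bound holds for an $m\times\sqrt m$ matrix times a $\sqrt m\times m$ matrix.

**Lemma 7.1.** *Suppose (14) holds, all states so far are centered, and (13) held in all earlier rounds. Then with high probability we can compute $\Delta y$, the budgets and $J$ batches using $\tilde O(k+m)$ block operations and $\tilde O((1+J/\sqrt m)\,m^{2.047})$ additional time. We also obtain an explicit $F$ with $\tilde O(m)$ rows such that $\hat K=F^TF$ satisfies $\|U\hat KU-I\|\le\eta^2$.*

**Proof.** For $0\le l\le\ell$, let $S^l=W^{(\nu-l)}U$. By Lemma 4.2(1) and (13), $\|S^l\|\le2$ and $\|S^l-S^{l+1}\|_F\le1$. The numbers $\tau_j=\sum_l\|S^l_j\|^2$ sum to $\tilde O(m)$. By (14) and Fact 2.1(1), Gaussians with covariance $ZZ^T$ give estimates $\tau_j\le\hat\tau_j\le O(\tau_j)$.

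Let $\gamma=\eta^5$. Keep index $j$ with probability $p_j=\min(1,\hat\tau_j/\gamma)$, and give it weight $1/p_j$. We use the *same* sample for all $\ell+1$ matrices $H^{(\nu-l)}$, and define $\hat K$ and $\hat K^+$ from the sampled matrices by (4). Each of the $\tilde O(m)$ sampled rows costs $O(1)$ block operations. By Fact 2.1(3), each $(S^l)^TS^l$ is approximated with spectral error $O(\sqrt{\gamma\log D})\le\eta^2$. This gives the bound on $\hat K$.

Sharing the sample makes differences accurate in Frobenius norm. Index $j$ contributes to $(S^l)^TS^l-(S^{l+1})^TS^{l+1}$ a matrix of Frobenius norm at most

$$\min\big(\tau_j,\ 2\sqrt{\tau_j}\,\|S^l_j-S^{l+1}_j\|\big).$$

Regard these contributions as vectors of length $m^2$. Each sampling error then has norm at most $\gamma$, and their total variance is at most $4\gamma$. Fact 2.1(3) gives $\|U(\hat K-\hat K^+)U-E\|_F\le\eta^2$. So the matrix

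$$\hat E=(U\hat KU)^{-1}\,U(\hat K-\hat K^+)U$$

satisfies $\|\hat E-E\|_F=O(\eta^2)$.

For a standard Gaussian vector $\zeta$, define $\xi$ by $U\xi=\hat K^{-1}F^T\zeta$. Then $\xi$ has covariance $(U\hat KU)^{-1}$, and $U\hat E\xi=(I-\hat K^{-1}\hat K^+)U\xi$. These formulas involve only explicit matrices, so we evaluate them $\sqrt m$ vectors at a time by rectangular multiplication.

Multiplying a vector by $K$ or $K^+$ takes $\tilde O(k)$ block operations. So we can compute $\Delta y$, and also $UE\xi=(I-K^{-1}K^+)U\xi$ for the vectors of one extra batch. With these, Fact 2.1(1) estimates every term of (5) within a constant factor. ∎

**Lemma 7.2.** *With high probability, (14) can be maintained through all rounds using $\tilde O(k+m)$ block operations and $\tilde O(m^{2.547})$ time in total.*

**Proof.** We initialize as in [KLMMS14]. Start with $\lambda=D^{O(1)}$, large enough that $H+\lambda I$ is close to $\lambda I$, and halve $\lambda$ until it is negligible. At each stage the previous preconditioner supplies sampling probabilities for the rows of $W$. We form the sampled version of $H+\lambda I$ and invert its Cholesky factor in time $\tilde O(m^\omega)$. There are $O(\log D)$ stages.

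In each round, let $P=2(Z^T\hat KZ-I)$, so that $\|P\|\le1$. Let $p=2\lceil\ln D\rceil$ and $\Sigma=P^p$. Estimate $\mathrm{tr}\,\Sigma$ by Fact 2.1(1). Then multiply $\tilde O(1+\mathrm{tr}\,\Sigma)$ standard Gaussians by $P^{p/2}$, enough that their empirical covariance $\hat\Sigma$ satisfies $\|\hat\Sigma-\Sigma\|\le\theta$. Set

$$Z^+=Z(I-\theta\,\hat\Sigma P).$$

This low-rank update takes time $\tilde O((1+\mathrm{tr}\,\Sigma/\sqrt m)\,m^{2.047})$.

Up to spectral error $O(\theta^2)$, the matrix $(Z^+)^TK^+Z^+$ equals $\varphi(P)$, where $\varphi(t)=(1+t/2)(1-\theta t^{p+1})^2$. Because $\theta(p+1)\le1/10$, the function $\varphi$ is increasing on $[-1,1]$. Its values there lie in $[\frac12+\theta,\frac32-\theta]$, so (14) is preserved.

To bound the total rank, consider the potential $\|Z^TKZ-I\|_F^2$, which starts below $m$. Replacing $K$ by $K^+$ raises it by $O(\eta\sqrt m)$. Since $Z^TKZ$ is within $O(\eta)$ of $I+P/2$, replacing $Z$ by $Z^+$ changes it by

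$$-2\theta\,\mathrm{tr}\big(\hat\Sigma P^2(I+P/2)\big)\pm O(\theta^2)\,\mathrm{tr}\,\hat\Sigma\ \le\ -\theta\,\mathrm{tr}(\hat\Sigma P^2)+O(\theta^2)\,\mathrm{tr}\,\hat\Sigma .$$

Fact 2.1(1) gives $\mathrm{tr}\,\hat\Sigma\le2\,\mathrm{tr}\,\Sigma$ and $\mathrm{tr}(\hat\Sigma P^2)\ge\frac12\mathrm{tr}\,P^{p+2}$. The inequality $t^{p+2}\ge\frac14(t^p-2^{-p})$ gives $\mathrm{tr}\,P^{p+2}\ge\frac14(\mathrm{tr}\,\Sigma-1)$. So the change is at most $\theta-\frac\theta{10}\mathrm{tr}\,\Sigma$. Over $\tilde O(\sqrt m)$ rounds, the traces therefore sum to $\tilde O(m)$, which gives the time bound. ∎

## 8 Algorithm for Minimum Cost Multicommodity Flow

**Proof of Theorem 1.1.** We may assume that $n\le2m$, that $u\ge1$, and that each demand vector sums to zero. Let $\Gamma=mk\mathsf U^2$ and $\epsilon'=\epsilon/(5\Gamma)$. We build an instance of (1) with $k+1$ blocks.

Add a new vertex joined to every old vertex by an auxiliary edge in each direction. Block $i$ consists of the flow of commodity $i$ in this graph, together with its conservation constraints. Its starting value is $u(e)/2$ on each original edge. On each pair of auxiliary edges, choose starting values that are at least $1$ and whose difference meets the demand at the old endpoint.

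The last block has variables $\sigma_e$ and $o_e$ with starting values $u(e)$ and $ku(e)/2$. The $m$ linking constraints are

$$\sum_if_i(e)+\sigma_e-o_e=u(e).$$

Auxiliary edges and the variables $o_e$ have cost $(2\Gamma+1)/\epsilon'$. Finally, each variable $x_j$ receives a partner $x_j'\ge0$ of cost zero, with the block constraint $x_j+x_j'=2x_j^0$.

The partner constraints give (A1) and (A2), and varying $\sigma$ gives (A3), for some $D=\mathrm{poly}(mk\mathsf U/\epsilon)$ with $D\ge1/\epsilon'$. Apply Theorem 6.2.

The original costs contribute at most $\Gamma$ in magnitude at any point of $X$. So if the flow instance is feasible, the penalized variables in the output sum to at most $\epsilon'$. If they sum to more, we report infeasibility. Otherwise we discard the auxiliary edges and divide the flows by $1+2\epsilon'$. This restores the capacities and leaves errors of at most $\epsilon$ in the demands and in the cost.

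After the partners are eliminated, a block operation is a Laplacian solve on $O(m)$ edges, which takes time $\tilde O(m)$ (see Appendix A). Since $N=O(mk)$, the total time is

$$\tilde O\Big(m^{1.5}(m+k)+\big(1+\sqrt{k/m}\big)m^{2.547}\Big)=\tilde O\big(m^{1.55}(m+k)\big).\qquad∎$$

Corollary 1.2 is proved in Appendix B.

## 9 Comments/Extensions

Theorem 6.2 uses nothing about graphs. For example, the dual of a two-stage stochastic linear program is block-angular, with one linking constraint for each first-stage variable. Under (A1)–(A3), the number of passes over the scenarios is therefore about the square root of the first-stage dimension.

Our result has three limitations. The powers of the logarithms are large, and we have not tried to reduce them. We count real operations and do not analyze bit complexity. We also claim no improvement for exact rational solutions, where $\log(1/\epsilon)$ may be polynomial in $m$.

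The exponent exceeds $2.5$ only because of the rectangular matrix products in Section 7. Going below $m^{2.5}$ when $k$ is close to $m$ would need fewer rounds, or a way to leave most commodities untouched in most rounds.

## Appendix A: Obtaining Exact Conservation from Approximate Solves

A Laplacian system with $O(m)$ edges can be solved to relative error $D^{-c}$ in its energy norm in time $\tilde O(m)$, with high probability [ST14]. By (C3), all conductances and all nonzero eigenvalues in our systems lie in $D^{\pm O(1)}$. So these solves, and the Richardson iterations of Section 7, can be given additive error $D^{-c}$ for any constant $c$.

The analysis needs only two identities to hold exactly: $B\dot x=0$ and $\dot s-A^T\Delta y\in\mathrm{range}(B^T)$. For the second, we compute $\dot s$ as $A^T\Delta y-B^T\phi$ from the approximate potentials $\phi$. For the first, we route the small remaining excess of $\dot x$ over the auxiliary edges, and give each partner the opposite velocity. The final point $\bar x$ is repaired in the same way.

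These repairs change the velocities by $D^{-c+O(1)}$. Since $R_i\ge\eta\sqrt{\Lambda/k}\ge D^{-2}$, the resulting errors in (7) and (11) are absorbed by the error terms in Theorem 5.1. Errors of size $D^{-c}$ in $\Delta y$ and in the batches are absorbed in the same way, there and in Lemma 6.1.

## Appendix B: Maximum Concurrent and Maximum Weighted Flow

**Proof of Corollary 1.2.** Replace each undirected edge $\{a,b\}$ by the arcs $ap$, $bp$, $pq$, $qa$, $qb$ of the same capacity, where $p$ and $q$ are new vertices. Merge pairs with a common source, so that $k\le n$. In both problems, a nonzero optimum lies within a factor $\mathrm{poly}(m\mathsf U)$ of $1$.

For concurrent flow, we binary search for the throughput on a grid of spacing $\epsilon/\mathrm{poly}(m\mathsf U)$. Each test is one call to Theorem 1.1, after scaling the data to integers.

For weighted flow, add a hub joined to every vertex in both directions by arcs of large capacity. For source $i$, the arc from a sink to the hub costs minus the weight of that pair. The other arcs into the hub, and the arc from the hub to source $i$, cost zero. Every other arc out of the hub costs more than the largest weight. By cycle decomposition, the minimum cost of $k$ circulations is minus the maximum weighted flow.

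In both cases we use error $\epsilon/\mathrm{poly}(m\mathsf U)$. Decompose each returned flow into paths and cycles. Deleting paths whose total value is of the order of this error leaves a flow from the source to its sinks, or a circulation, that is conserved exactly. This loses at most an $\epsilon$ fraction of each demand, or of the objective. We find such a subflow by one single-commodity flow computation per source, with the returned flow, rounded down to a fine grid, as the capacities. Each computation takes time $\tilde O(m^{1.5})$ [DS08], for a total of $\tilde O(m^{2.5})$. ∎
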